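# Schottky maps: exact regularity in the plane and rigidity in space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Merenkov conjectured that quasisymmetric maps between planar relative Schottky sets of measure zero are infinitely differentiable. We determine their exact regularity. They are always twice continuously differentiable, no modulus of continuity for the second derivative holds in general, and they are three times differentiable only if they are Möbius. In dimensions $n\ge 3$ we prove that every such map is Möbius, which removes the porosity hypothesis from a theorem of Bonk, Kleiner and Merenkov. The methods also cover packings with tangencies.

## 1. Introduction

A *packing* in a domain $\Omega\subset\mathbb R^n$, $n\geq2$, is a family of pairwise disjoint open round balls $B_i$ with $\overline{B_i}\subset\Omega$. Its *residual set* is $S=\Omega\setminus\bigcup B_i$. The packing is *full* if $S$ has measure zero. A *tangency point* is a point on two of the spheres $\partial B_i$. If there are no tangency points, $S$ is called a *relative Schottky set*.

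A *packing map* is a locally quasiconformal, orientation-preserving embedding $F:\Omega\to\mathbb R^n$ such that every $F(B_i)$ is a round ball. We write $f=F|_S$.

Up to a reflection, every locally quasisymmetric homeomorphism between relative Schottky sets arises in this way. One fills in the balls by the Beurling–Ahlfors or Tukia–Väisälä extension; see [BKM, §5] and [M1, Lemma 9.1], whose proof is local and independent of the dimension.

In the plane, derivatives are taken along $S$:
$$f'(p)=\lim_{S\ni z\to p}\frac{f(z)-f(p)}{z-p},\qquad f''=(f')',\qquad f'''=(f'')'.$$

### Previous results

Bonk, Kleiner and Merenkov [BKM] proved that quasisymmetric maps between measure zero Schottky sets in the whole sphere are Möbius. For relative Schottky sets in dimensions $n\geq3$ they obtained this conclusion under *local porosity*, which requires balls of comparable size at every location and scale.

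In the plane, non-Möbius maps are abundant. Merenkov [M1, Theorems 1.2 and 1.4] proved that quasisymmetric maps between measure zero relative Schottky sets in Jordan domains have a nonzero, locally Lipschitz derivative. This differentiability underlies the rigidity theory of carpet Julia sets and Kleinian carpets; see [BLM, M2, M3].

He and Schramm proved $C^2$ convergence of circle packings to the Riemann map [HS2], and $C^\infty$ convergence in the hexagonal case [HS3]. Motivated by the latter, Merenkov conjectured that $f$ has derivatives of all orders [M1, Conjecture 1.3], and he raised the question again in [M2]. To my knowledge, even the existence of $f''$ was open. For packings with tangencies, Luo and Zhang [LZ] proved pointwise conformality results for packings generated by subdivision rules.

### New results

**Theorem 1.** *Let $F$ be a packing map of a full packing in a planar domain, and let $f=F|_S$.*

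**(a)** *The derivative $f'$ exists on $S$, never vanishes, and is locally Lipschitz.*

**(b)** *The derivative $f''$ exists and is continuous on the set of non-tangency points of $S$. If $S$ is a relative Schottky set, $f$ is the restriction of a $C^2$ map on $\Omega$.*

**(c)** *Suppose that $f''$ exists on $S$ and that*
$$\limsup_{S\ni z\to p}\frac{|f''(z)-f''(p)|}{|z-p|}<\infty\quad\text{for every }p\in S.$$
*Then $f$ is the restriction of a Möbius transformation. In particular, this holds if $f'''$ exists on $S$.*

By [M1, Theorem 1.1], every measure zero relative Schottky set in a Jordan domain admits a non-Möbius quasisymmetric map onto another relative Schottky set. So Merenkov's conjecture holds through order two, and fails at order three for **every** such set. Part (b) is also sharp.

**Theorem 2.** *Let $\omega:(0,\infty)\to(0,\infty)$ be increasing with $\omega(0+)=0$. There is a quasisymmetric map $f:S\to\tilde S$ between measure zero relative Schottky sets in Jordan domains such that, for every open set $V$ meeting $S$,*
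$$\sup_{z\neq w\in S\cap V}\frac{|f''(z)-f''(w)|}{\omega(|z-w|)}=\infty .$$

In higher dimensions there is a Liouville theorem with no geometric hypothesis on the packing.

**Theorem 3.** *Let $n\geq3$. Every packing map of a full packing in a domain of $\mathbb R^n$ agrees on the residual set with a Möbius transformation. In particular, every locally quasisymmetric map from a measure zero relative Schottky set onto a relative Schottky set is Möbius.*

The proofs do not use the differentiability theorem of [M1] or the rigidity theorems of [BKM]. Several ideas are borrowed. Successive reflections are used in [BKM]. Comparison with Möbius maps through the fixed point index comes from [HS1, HS2] and [M1]. Lemma 3.1 is a length–volume argument in the spirit of Schramm [Sch].

The main new tools are a maximum principle and an area theorem for divided differences (§§4–5), and a contraction estimate for the Schwarzian derivative (§6).

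## 2. Preliminaries

Here $K$-quasiconformal means $\|DF\|^n\le KJ_F$ almost everywhere. We use the following standard facts [V, G].

- Quasiconformal maps are locally quasisymmetric, preserve null sets, and are differentiable with invertible derivative almost everywhere.
- Normalized families of $K$-quasiconformal maps are compact.
- Spheres and points are removable, without increasing $K$.
- A $1$-quasiconformal map of the sphere is Möbius. For $n\ge3$ the same holds on any domain.

Call a point of $S$ *buried* if it lies on no sphere $\partial B_i$. We need three elementary properties of packings.

**(P1)** Only finitely many balls of radius at least $\varepsilon$ meet a given bounded set. There are at most countably many tangency points.

**(P2)** In a full packing, each neighbourhood of a point of $S$ contains infinitely many balls. Hence each $\partial B_i$ is nowhere dense in $S$, and buried points are dense in $S$ by Baire's theorem.

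**(P3)** If $x,y\in S$ and $[x,y]\subset\Omega$, replacing each chord by a shortest spherical arc gives a path in $S$ of length at most $\frac\pi2|x-y|$. The set $S$ is connected; compare [M1, Lemma 2.1].

We also use families of disjoint round balls in the sphere $\mathbb R^n\cup\{\infty\}$, where half-spaces count as balls. Write $\mathcal P_k\to\mathcal P$ if every ball of $\mathcal P$ is a limit of balls of $\mathcal P_k$, and every nondegenerate subsequential limit of such balls belongs to $\mathcal P$. In all our sequences the spherical radii stay away from $\pi$. Ordering the balls by size and diagonalizing then gives a convergent subsequence. A *complementary pair* consists of two disjoint balls with the same boundary.

**Lemma 2.1 (good scales).** *If $p\in S$ is not a tangency point, there are $s_k\to0$ such that, for each $k$, at most one ball of radius at least $10s_k$ lies within distance $s_k$ of $p$. In particular, no limit of the packings $\{(B_i-p)/s_k\}$ is a complementary pair.*

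*Proof.* Let $r_i$ be the radius of $B_i$, and put
$$I_i=\{s>0:\operatorname{dist}(p,B_i)\le s\le r_i/10\}.$$
These sets form a locally finite family of closed subsets of $(0,\infty)$. If $s\in I_i$, then $B_i$ contains a ball of radius $10s$ centred within $11s$ of $p$. Since $11\sqrt3<20$, no $s$ lies in three of the sets.

Suppose every $s\in(0,s_0]$ lies in two of them. Then the disjoint closed sets $I_i\cap I_j$, $i<j$, form a locally finite cover of $(0,s_0]$. By connectedness one of them contains $(0,s_0]$, so $p$ is a tangency point. This proves the first claim.

Limit balls omit $0$ and $\infty$. A complementary pair would therefore consist of two half-spaces with $0$ on their boundary, which the first claim excludes. ∎

## 3. Limits of packing maps and the proof of Theorem 3

The first lemma says that balls which shrink to points leave no distortion in the limit.

**Lemma 3.1.** *Let $\mathcal P_k\to\mathcal P$. Let $F_k:U\to\mathbb R^n$ be $K$-quasiconformal maps converging locally uniformly to a quasiconformal map $F$. Suppose that $F_k$ maps each ball of $\mathcal P_k$ with closure in $U$ onto a ball, and that $DF_k$ is conformal almost everywhere outside the balls of $\mathcal P_k$. Then $DF$ is conformal almost everywhere on $T=U\setminus\bigcup\mathcal P$.*

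*Proof.* Fix an orthogonal matrix $O$ and put $\tau(A)=\frac1n\operatorname{tr}(O^{\mathsf T}A)$. Suppose $F_k$ maps a ball $B$ of radius $r$, with $\overline B\subset U$, onto $B(\tilde c,\tilde r)$. The divergence theorem gives
$$\int_B\tau(DF_k)=\frac1n\int_{\partial B}\langle F_k-\tilde c,O\nu\rangle\le\frac{\tilde r}{r}|B|=|B|^{1-1/n}|F_k(B)|^{1/n}.$$
Outside the balls we have $\tau(DF_k)\le J_{F_k}^{1/n}$. On all of $U$ we have $\tau(DF_k)\le(KJ_{F_k})^{1/n}$.

Let $Q\subset U$ be a closed ball. Let $E_k$ be the part of $Q$ covered by balls of $\mathcal P_k$ that are not contained in $Q$. Hölder's inequality yields
$$\frac1n\int_{\partial Q}\langle F_k,O\nu\rangle=\int_Q\tau(DF_k)\le\big(|Q|^{1-1/n}+K^{1/n}|E_k|^{1-1/n}\big)|F_k(Q)|^{1/n}.$$
An interior point of $Q$ that lies in infinitely many $E_k$ lies in the closure of a ball of $\mathcal P$. Hence $\limsup|E_k|\le|Q\setminus T|$. Also $\limsup|F_k(Q)|\le|F(Q)|$.

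Let $k\to\infty$, divide by $|Q|$, and shrink $Q$ to a density point of $T$ at which $F$ has a derivative $A$. We obtain $\tau(A)\le|\det A|^{1/n}$ for every $O$. Choose $O$ from the polar decomposition of $A$. Then the arithmetic mean of the singular values of $A$ is at most their geometric mean, so they are all equal. ∎

Call $(G,\mathcal P)$ a *round pair* if $G$ is a quasiconformal homeomorphism of the sphere, $\mathcal P$ is a family of disjoint balls that $G$ maps onto balls, and $DG$ is conformal almost everywhere outside these balls. The next statement is a variant of [BKM, Theorem 1.1]. Lemma 3.1 gives it a short proof.

**Proposition 3.2.** *If $(G,\mathcal P)$ is a round pair and $\mathcal P$ is not a complementary pair, then $G$ agrees outside the balls with an orientation-preserving Möbius transformation.*

*Proof.* Let $G$ be $K$-quasiconformal. Consider all round pairs $(H,\mathcal Q)$ such that $H$ is $K$-quasiconformal, $H=G$ outside $\bigcup\mathcal P$, and every ball of $\mathcal Q$ lies in a ball of $\mathcal P$. No such $\mathcal Q$ is a complementary pair.

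By Lemma 3.1 this class is sequentially compact. Choose a pair that minimizes the largest spherical radius $\rho$ of a ball of $\mathcal Q$, where $\rho=0$ for the empty family.

Suppose $\rho>0$, and let $B\in\mathcal Q$ have radius $\rho$. Let $R$ and $\tilde R$ be the reflections in $\partial B$ and $\partial H(B)$. Replace $H$ on $B$ by $\tilde RHR$. Replace $B$ by the balls $R(B')$, where $B'\in\mathcal Q\setminus\{B\}$. The new pair belongs to our class, and the new balls are proper subsets of $B$.

Only finitely many balls have radius $\rho$, so finitely many such steps contradict minimality. Thus $\mathcal Q$ is empty and $H$ is Möbius. ∎

**Corollary 3.3.** *Let $F$ be a packing map of a full packing, with $0\in S$ and $F(0)=0$. Let $s_k$ be good scales at $0$. Suppose there are points $x_k$ with $|x_k|=s_k$ and $|F(x_k)|\asymp s_k$. Then, along a subsequence, there is an orientation-preserving linear similarity $\Lambda$ such that*
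$$F(x)=\Lambda x+o(s_k)\quad\text{uniformly on }S\cap B(0,Ls_k),\ \text{for every }L.$$

*Proof.* Along a subsequence, the maps $F(s_kx)/s_k$ converge to a quasiconformal map $G$ fixing $0$ and $\infty$, and the rescaled packings converge to some $\mathcal P$. By Lemma 3.1, $(G,\mathcal P)$ is a round pair.

By Lemma 2.1 and Proposition 3.2, $G$ is Möbius outside $\bigcup\mathcal P$. This set contains $0$, $\infty$, and all limits of points of $S/s_k$. ∎

**Proof of Theorem 3.** The restriction of $F$ to $\partial B_i$ is locally quasisymmetric. It is therefore a quasiconformal map between spheres of dimension $n-1\geq2$.

Almost every $p\in\partial B_i$ is a non-tangency point at which this restriction has an invertible derivative. Apply Corollary 3.3 at $p$, with $x_k\in\partial B_i$. It shows that this derivative is conformal. Hence $F|_{\partial B_i}$ is $1$-quasiconformal, and it extends to a Möbius map $m_i$ with $m_i(B_i)=F(B_i)$.

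Define $\hat F=F$ on $S$ and $\hat F=m_i$ on $B_i$. Replacing $F$ in finitely many balls does not increase its dilatation on any relatively compact subdomain. By (P1) these finite replacements converge locally uniformly to the injective map $\hat F$. So $\hat F$ is locally quasiconformal. It is conformal on the balls, hence almost everywhere. By Liouville's theorem it is Möbius. ∎

## 4. Maximum principles for divided differences

In §§4–6, $F$ is a packing map of a full planar packing, and $C_i=\partial B_i$. We use the divided differences
$$f[u,v]=\frac{f(u)-f(v)}{u-v},\qquad f[u,v,z]=\frac{f[u,z]-f[u,v]}{z-v},$$
which are symmetric in their arguments.

Call a bounded open set $D$ *saturated* if $\overline D\subset\Omega$ and $\partial D\subset S$. Each $B_i$ then lies in $D$ or misses $D$. The *saturation* of a small disc is its union with all the $B_i$ that meet it. By (P1) this is a saturated set, and buried points have arbitrarily small saturated neighbourhoods.

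Let $D$ be saturated, let $g$ be continuous on $S\cap\overline D$, and let $a\notin g(S\cap \overline D)$. Extend $g$ continuously to $\overline D$. Additivity of the Brouwer degree gives
$$\deg(g,D,a)=\sum_{B_i\subset D}\deg(g,B_i,a),\tag{1}$$
with finitely many nonzero terms. These degrees do not depend on the extension.

We use the **circle index lemma** of Strebel and He–Schramm ([HS1]; see [M1, Lemma 7.2]):

> Let $\alpha,\beta$ be orientation-preserving homeomorphisms of a circle onto round circles, with $\alpha\ne\beta$ everywhere. Then $\alpha-\beta$ has nonnegative winding number about $0$. The winding number is $1$ if one image circle lies strictly inside the other.

The case of equal image circles follows from the others by a small translation.

### 4.1. The first derivative

**Lemma 4.1.** *If $D$ is saturated and $u\neq v$ lie in $S\cap D$, then $f[u,v]$ lies in the convex hull of $\{f[u,z]:z\in\partial D\}$.*

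*Proof.* Suppose not, and let $m_0$ be the affine map that agrees with $f$ at $u$ and $v$. Since
$$f(z)-m_0(z)=(z-u)\big(f[u,z]-f[u,v]\big),$$
we have $\deg(f-m_0,D,0)=1$. The same holds for all Möbius maps close to $m_0$.

By (P2), choose very small discs $B,B'\subset D$ of the packing near $u$ and $v$. The affine map $m_1$ taking their centres to the centres of $F(B),F(B')$ is close to $m_0$. Postcompose it with a hyperbolic Möbius map, close to the identity, that strictly expands $F(B)$ and strictly contracts $F(B')$. For the resulting map $m$, the circles $m(\partial B)$ and $f(\partial B)$ are strictly nested, and likewise for $B'$.

The set $(f-m)(S\cap\overline D)$ is null, because a difference of quasiconformal maps sends null sets to null sets [M1, Lemma 9.2]. Apply (1) to $f-m$ at a small value outside this set. The circle index lemma gives $1\ge2$, a contradiction. ∎

It follows that $f$ is locally Lipschitz. Since $F^{-1}$ is also a packing map of a full packing, $f$ is locally bi-Lipschitz.

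A large disc close to a point can prevent that point from having saturated neighbourhoods of a given size. We remove such a disc by reflection. Let $B$ be a disc of the packing, and let $R,\tilde R$ be the reflections in $\partial B$ and $\partial F(B)$. Consider the map equal to $F$ on $\Omega\setminus B$ and to $\tilde RFR$ on $R(\Omega\setminus B)$. It is a packing map of the full packing formed by the other discs and their reflections.

Its restriction to the residual set $S\cup R(S)$ extends $f$. We call this restriction a *double* of $f$. Buried points of $S$ remain buried in the double.

**Lemma 4.2.** *Let $s_k$ be good scales at $0\in S$, let $j\in\{1,2\}$, and let $m$ be a Möbius map fixing $0$. Suppose that, for every $L$,*
$$f=m+o(s_k^j)\quad\text{uniformly on }S\cap\{s_k/L\le|z|\le Ls_k\}.$$
*Then, along a subsequence, there are maps $f_k$, each equal to $f$ or to a double of $f$, and neighbourhoods $D_k$ of $0$, saturated for $f_k$, such that*
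$$|z|\asymp s_k\quad\text{and}\quad f_k(z)=m(z)+o(s_k^j)\quad\text{uniformly on }\partial D_k.$$

*Proof.* Let $B^k$ be the exceptional disc allowed by Lemma 2.1. Suppose that, along a subsequence, it is absent, or has radius $O(s_k)$, or has distance at least a fixed multiple of $s_k$ from $0$. Then take $f_k=f$, and let $D_k$ be the saturation of $B(0,\delta s_k)$ for a small fixed $\delta$.

Otherwise we may assume that $B^k/s_k$ converges to a half-plane bounded by a line $\ell$ through $0$. The reflections $R_k$ in $\partial B^k/s_k$ converge to the reflection in $\ell$. Let $f_k$ be the double across $B^k$, and let $D_k$ be the saturation of $B(0,s_k/2)$ in the doubled packing. All other original discs meeting $B(0,s_k)$ have radius below $10s_k$. Hence $s_k/2\le|z|\le22s_k$ on $\partial D_k$ for large $k$.

Put $g_k(z)=m^{-1}(f(s_kz))/s_k$. On $S/s_k$, within any fixed annulus about $0$, we have $g_k(z)=z+o(s_k^{j-1})$. Choose three points of $\partial B^k/s_k$ converging to distinct nonzero points of $\ell$. The Möbius map $T_k$ that agrees with $g_k$ at these points satisfies $T_k(z)=z+o(s_k^{j-1})$ locally uniformly.

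The reflection in the image circle is $T_kR_kT_k^{-1}$. On the reflected side, the double of $g_k$ is therefore
$$T_kR_kT_k^{-1}g_kR_k(z)=z+o(s_k^{j-1}).$$
Undoing the normalization proves the lemma. ∎

**Proposition 4.3.** *At every non-tangency point $p\in S$, the quotient $f[u,v]$ has a nonzero limit as $u,v\to p$ with $u\ne v$. Thus $f'$ exists and is continuous on the set of non-tangency points.*

*Proof.* Assume $p=f(p)=0$. Since $S$ is connected and $f$ is locally bi-Lipschitz, Corollary 3.3 applies. It gives the hypothesis of Lemma 4.2 with $j=1$ and $m(z)=\lambda z$, where $\lambda\neq0$. Applying Lemma 4.1 to $f_k$, we get
$$\limsup_{u,v\to0}|f[u,v]-\lambda|\le\max_{z\in\partial D_k}\Big|\frac{f_k(z)}z-\lambda\Big|.$$
The right side tends to $0$ as $k\to\infty$. ∎

### 4.2. Second divided differences

For distinct buried points $u,v$, define
$$h_{u,v}(z)=\frac{f[u,v,z]}{f[u,z]}=\frac1{z-v}\left(1-\frac{f[u,v]\,(z-u)}{f(z)-f(u)}\right).\tag{2}$$
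By Proposition 4.3 this function extends continuously to $S$. Away from $u,v$ it is locally Lipschitz, and it has a continuous derivative on the non-tangency points.

For a Lipschitz function $h$ on $C_i$, define the signed area
$$A_i(h)=\tfrac12\operatorname{Im}\oint_{C_i}\bar h\,dh=\int_{\mathbb C}\deg(h,B_i,a)\,dA(a).$$

**Lemma 4.4.** *Let $h=h_{u,v}$ and let $D$ be saturated.*

**(i)** *Every $A_i(h)$ is nonnegative. If $h|_{\partial D}$ is $L$-Lipschitz, then $\sum_{B_i\subset D}A_i(h)\le L^2|D|$.*

**(ii)** *For every $a\in\mathbb C$, we have $\max_{S\cap\overline D}|h-a|=\max_{\partial D}|h-a|$.*

*Proof.* The set $h(S)$ is null, so (1) holds for almost every value. From (2),
$$\frac{z-v}{z-u}\,\big(h(z)-a\big)=\frac{1-a(z-v)}{z-u}-\frac{f[u,v]}{f(z)-f(u)}.$$
Since $u,v\notin\overline{B_i}$, the factor $(z-v)/(z-u)$ has winding number zero on $C_i$. Except for one value of $a$, both terms on the right map $C_i$ homeomorphically onto round circles, preserving orientation. The circle index lemma gives $\deg(h,B_i,a)\geq0$ for almost every $a$.

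Now integrate (1) in $a$. The integral of $\deg(h,D,a)$ equals the integral over $D$ of the Jacobian of an $L$-Lipschitz extension of $h|_{\partial D}$. This proves (i).

For (ii), put $r=\max_{\partial D}|h-a|$, and suppose $|h(z_0)-a|>r$ for some $z_0\in S\cap D$. Follow a ray from $z_0$ until it meets $\partial D$, and apply (P3). This gives a rectifiable arc in $S\cap\overline D$ from $z_0$ to $\partial D$.

The function $h$ is nonconstant on the initial subarc where $|h-a|>r$. Hence $h'(w)\ne0$ at some non-tangency point $w\neq u,v$ of that subarc. By continuity and (P2), there is also a buried point $w\in D\setminus\{u,v\}$ with $h'(w)\neq0$ and $|h(w)-a|>r$.

Let $D'\subset D$ be a small saturated neighbourhood of $w$. Comparison with the linear part of $h$ gives $\deg(h,D',b)=1$ for all $b$ near $h(w)$. On the other hand, $\deg(h,D,b)=0$ because $|b-a|>r$. This contradicts (1), whose terms are nonnegative for almost every $b$. ∎

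**Proof of Theorem 1(a).** Fix $p\in S$ and a saturated neighbourhood $D_0$ of $p$. By (2), the functions $h_{u,v}$ with $u,v$ near $p$ are uniformly bounded and uniformly Lipschitz on $\partial D_0$. By Lemma 4.4(ii) they are uniformly bounded on $S\cap D_0$.

By (P2), $f[u,v,z]$ is therefore bounded on all distinct triples near $p$. So $f[u,v]$ is Lipschitz in each variable near $(p,p)$, and it extends to a Lipschitz function across the diagonal. Its diagonal values are $f'$. They are nonzero because $f$ is locally bi-Lipschitz. ∎

## 5. The second derivative

We prove Theorem 1(b). Let $p$ be a non-tangency point. Normalize so that $p=f(p)=0$ and $f'(0)=1$. On $S\setminus\{0\}$ put
$$h(z)=\lim_{u,v\to0}h_{u,v}(z)=\frac1z-\frac1{f(z)}.$$
Let $D_0$ be a saturated neighbourhood of $0$. As above, $h$ is bounded there. Since $f[\cdot,\cdot]$ is Lipschitz near $(0,0)$, for $z,w$ near $0$ we have
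$$|h(z)-h(w)|=\frac{|z-w|}{|zw|}\left|\frac{f[z,w]}{f[0,z]f[0,w]}-1\right|\le C\left|\frac1z-\frac1w\right|\big(|z|+|w|\big).\tag{3}$$

**Step 1: an area theorem.** Let $I$ be the set of indices with $B_i\subset D_0$ and $0\notin C_i$. On each such circle, $h_{u,v}\to h$ uniformly with bounded Lipschitz constants. Lemma 4.4(i) and Fatou's lemma give
$$\sum_{i\in I}A_i<\infty,\qquad\text{where }A_i=A_i(h).\tag{4}$$

Parametrize $C_i$ by $1/z=c+re^{i\theta}$. Then $1/f(z)=\tilde c+\tilde re^{iH(\theta)}$, where $H$ is $C^1$ and $H(\theta+2\pi)=H(\theta)+2\pi$. Put $b_i=c-\tilde c$. A direct computation gives
$$2A_i=\int_0^{2\pi}\Big(r^2+\tilde r^2H'-r\tilde r(1+H')\cos(H-\theta)\Big)d\theta.$$
Now $\int H'=2\pi$ and $\int(H'-1)\cos(H-\theta)=0$. Therefore
$$2A_i=\int_0^{2\pi}\big|re^{i\theta}-\tilde re^{iH}\big|^2d\theta=\int_0^{2\pi}|h-b_i|^2\,d\theta.\tag{5}$$
Thus the signed area controls the oscillation of $h$ on $C_i$.

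**Step 2: $h$ is nearly constant at good scales.** Let $s_k$ be good scales at $0$. We claim that, along a subsequence, there is $a\in\mathbb C$ with
$$h\to a\quad\text{uniformly on }S\cap\{s_k/L\le|z|\le Ls_k\},\ \text{for every }L.\tag{6}$$

Use the coordinate $\zeta=s_k/z$. Let $S_k$ and $E_{k,i}$ be the images of $S\setminus\{0\}$ and $B_i$, and put $g_k(\zeta)=h(s_k/\zeta)$. By (3), on each compact subset of $\mathbb C\setminus\{0\}$ the functions $g_k$ are uniformly bounded and uniformly Lipschitz for large $k$.

Pass to a limit of the families $\{E_{k,i}\}_i$. The limit contains at most two half-planes, and by Lemma 2.1 they are not complementary. Let $W$ be the complement in $\mathbb C\setminus\{0\}$ of their closures. Then $W$ is a plane, half-plane or strip, possibly punctured. In particular it is nonempty and connected. Every finite limit of points of $S_k$ lies in $\overline W$.

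Fix a compact set $Q\subset W$, and let $I_k$ index the discs $E_{k,i}$ that meet $Q$. For large $k$ their radii $\rho_{k,i}$ are uniformly bounded, since otherwise the closure of a limit half-plane would meet $Q$. By disjointness, $\sum_{I_k}\rho_{k,i}^2\le C$. Moreover, $I_k\subset I$ for large $k$, and each fixed index belongs to only finitely many $I_k$. So (4) gives
$$\sum_{i\in I_k}A_i\to0.\tag{7}$$

Let $\beta_k$ be the function equal to $b_i$ on $E_{k,i}$. It is defined almost everywhere on $Q$, and it is uniformly bounded there by (5). Let $\chi$ be a smooth function supported in $Q$. Extend $g_k$ to a Lipschitz function near $Q$. Since $S_k$ is null,
$$0=\int\nabla(\chi g_k)=\sum_i\int_{\partial E_{k,i}}\chi g_k\,\nu\,ds.$$
It follows from (5) that
$$\left|\int\beta_k\nabla\chi\right|=\left|\sum_{i\in I_k}\int_{\partial E_{k,i}}\chi\,(b_i-g_k)\,\nu\,ds\right|\le C\|\chi\|_\infty\sum_{i\in I_k}\rho_{k,i}\sqrt{A_i}.$$
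The last sum tends to zero by Cauchy–Schwarz and (7). So the total variation of $\beta_k$ tends to zero locally in $W$. By compactness in $BV$ and connectedness of $W$, a subsequence converges in $L^1_{\rm loc}(W)$ to a constant $a$.

To deduce (6), let $\zeta_k\in S_k$ converge to a finite point $\zeta\ne0$. Given a small $\delta>0$, choose a closed disc $Q\subset W\cap B(\zeta,\delta)$. There are discs $E_{k,i_k}$ meeting $Q$ with $b_{i_k}\to a$. Since $\zeta_k\notin E_{k,i_k}$, for large $k$ we can choose $\xi_k\in\partial E_{k,i_k}\cap B(\zeta,\delta)$.

We have $g_k(\xi_k)-b_{i_k}\to0$. Otherwise the Lipschitz bound and the bound on the radii would keep $|g_k-b_{i_k}|$ bounded below on arcs of definite angle, contradicting (5) and (7). Hence $\limsup|g_k(\zeta_k)-a|\le C\delta$, with $C$ independent of $\delta$. This proves (6).

**Step 3: conclusion.** We have $f(z)=z/(1-zh(z))$. So (6) is the hypothesis of Lemma 4.2 with $j=2$ and $m(z)=z/(1-az)$. That lemma gives
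$$\varepsilon_k:=\max_{z\in\partial D_k}\left|\frac1z-\frac1{f_k(z)}-a\right|\to0.$$
Fix $k$, apply Lemma 4.4(ii) to $f_k$ and $D_k$, and let the buried points $u\neq v$ of $S$ tend to $0$. We get
$$\limsup_{u,v\to0}\ \sup_{z\in S\cap D_k}|h_{u,v}(z)-a|\le\varepsilon_k.$$
Let $k\to\infty$ and use the density of buried points. It follows that $f[u,v,z]\to a$ as distinct points $u,v,z\in S$ tend to $0$.

Thus $f[u,v,z]$ has a limit $a(p)$ at every non-tangency point $p$. Being defined by such limits, $a(p)$ is continuous in $p$. By §4 the limit persists when two arguments coincide. Consequently
$$\frac{f'(z)-f'(w)}{z-w}=f[z,z,w]+f[z,w,w]\to2a(p),$$
$$\frac{f(z)-f(w)-f'(w)(z-w)}{(z-w)^2}=f[w,w,z]\to a(p)$$
as $z,w\to p$. So $f''(p)=2a(p)$.

If there are no tangencies, these are the hypotheses of Whitney's $C^2$ extension theorem on the relatively closed set $S\subset\Omega$. This proves Theorem 1(b). ∎

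## 6. The third derivative

The Schwarzian derivative of a map between two circles is a real quadratic differential along the source circle. Small circles accumulate at every point of $S$ and have tangents in all directions. So a continuous Schwarzian must vanish. We now prove that boundedness is enough.

**Proposition 6.1.** *If $U\subset\Omega$ is open and $f''$ exists and is Lipschitz on $S\cap U$, then $f$ agrees with a Möbius map near each point of $S\cap U$.*

*Proof.* After shrinking $U$, the function $\phi=f''/f'$ is bounded and Lipschitz. Differentiating along the circles, define
$$q=\phi'-\tfrac12\phi^2\quad\text{almost everywhere on each }C_i\cap U.$$
This is the Schwarzian derivative of $f$. It is unchanged when $f$ is postcomposed with a Möbius map. It becomes $(q\circ m)(m')^2$ when $f$ is precomposed with a Möbius map $m$. Mapping $C_i$ and $f(C_i)$ to the real line shows that $q\,dz^2$ is real along $C_i$.

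Put
$$M=\sup_i\|q\|_{L^\infty(C_i\cap U)}<\infty,$$
and suppose $M>0$. Fix a point $p\in C_j\cap U$. We shall show that $|q|\le0.98M$ almost everywhere on $C_j$ near $p$. Since $p$ and $j$ are arbitrary, this is a contradiction.

Precompose $f$ with a Möbius map $m$ that takes the lower half-plane to $B_j$, with $m(0)=p$ and $|m'(0)|=1$. Postcompose so that $\phi(0)=0$. In a small neighbourhood $V$ of $0$ we then have
$$|q|\le1.01M,\qquad \tfrac12|\phi|^2\le0.01M,$$
and $f'$ has a continuous logarithm on $S\cap V$. Put $\psi=\operatorname{Re}\phi$.

*An estimate for one disc.* Let $B=B(c,r)$ be a disc of the packing with closure in $V$. It lies in the upper half-plane. On its boundary write $z=x+iy=c+re^{i\theta}$. The function $\tau=qe^{2i\theta}$ is real, and
$$d\phi=ir\tau e^{-i\theta}d\theta+E,\qquad d\psi=-\tau\,dx+\operatorname{Re}E,\qquad |E|\le0.01M\,|dz|.$$

Let $\ell(y)$ be the length of the horizontal chord of $B$ at height $y$. Let $\Delta(y)$ be the increment of $\psi$ from its left end to its right end. Both are zero if there is no such chord. Along the shorter arc between the ends, $x$ is monotone and the length is at most $\frac\pi2\ell$. Hence
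$$|\Delta(y)|\le1.03M\ell(y).\tag{8}$$

On average the bound is strictly better. Indeed,
$$\oint(z-c)\,d\phi=-\oint\phi\,dz=-\oint d\log f'=0,$$
which gives $|\int\tau\,d\theta|\le0.02\pi M$. Also
$$\int\Delta\,dy=\oint\psi\,dy=-\oint r\sin\theta\,d\psi.$$
Using $\sin^2\theta=\frac12(1-\cos2\theta)$ and $\int|\cos2\theta|=\int|\sin\theta|=4$, we obtain
$$\left|\int\Delta\,dy\right|\le(0.01\pi+2.02+0.04)Mr^2\le2.1Mr^2.\tag{9}$$

Since $\int\ell\,dy=\pi r^2$, (8) and (9) show that the two functions $d_\pm=1.03M\ell\pm\Delta$ are nonnegative and satisfy $\int d_\pm\,dy\geq Mr^2$.

Put $y_c=\operatorname{Im}c\ge r$, and let $0<t<1$. On $B$ we have $y\le2y_c$, and
$$\int_B\frac{dA}y=2\pi\Big(y_c-\sqrt{y_c^2-r^2}\Big)\le\frac{2\pi r^2}{y_c}.$$
Therefore
$$\int d_\pm\,y^{t-1}dy\geq Mr^2(2y_c)^{t-1}\geq\frac M{4\pi}\int\ell\,y^{t-1}dy.$$
As $1.03-\frac1{4\pi}<0.96$, this gives
$$\left|\int\Delta\,y^{t-1}dy\right|\le0.96M\int\ell\,y^{t-1}dy.\tag{10}$$

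*Summation.* Take a rectangle $[x_1,x_2]\times[0,y_0]\subset V$. Discs not contained in it cover only length $o(1)$ of its horizontal section at height $y$, as $y\to0+$. Indeed, for small $\delta$ and $y$, those of radius below $\delta$ must cross a vertical side. Each of the finitely many others covers length $O(\sqrt y)$.

Almost every horizontal line meets $S$ in a null set, and $\psi$ has a Lipschitz extension to the rectangle. Summing over the discs contained in the rectangle, we get, for almost every $y$,
$$\sum\ell(y)=x_2-x_1+o(1),\qquad\sum\Delta(y)=\psi(x_2)-\psi(x_1)+o(1).$$
Both sums are bounded for $0<y<y_0$. Sum (10) over these discs, multiply by $t$, and let $t\to0$. The measures $ty^{t-1}dy$ on $(0,y_0)$ converge to the unit mass at $0$, so
$$|\psi(x_2)-\psi(x_1)|\le0.96M(x_2-x_1).$$

On the real axis $q$ is real, so $|q|\le0.97M$ almost everywhere near $0$. In the original coordinate, $|q|\le0.98M$ almost everywhere on $C_j$ near $p$. This is the promised contradiction, and so $M=0$.

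*Conclusion.* Let $m_z$ be the Möbius map with the same $2$-jet as $f$ at $z$. On a small disc $V'\subset U$ centred on $S$, it is represented by a matrix that depends on $z\in S\cap V'$ in a Lipschitz way. Since $q=0$, the map $f$ is Möbius on each connected set $C_i\cap V'$, so $m_z$ is constant there.

Extend $m_z$ by that constant to $B_i\cap V'$. The extension is Lipschitz on $V'$, with zero gradient almost everywhere. Hence it is constant, and $f(z)=m_z(z)$ is Möbius on $S\cap V'$. ∎

**Proof of Theorem 1(c).** The hypothesis implies that $f''$ is continuous. Let $Z$ be the relatively closed set of points of $S$ near which $f$ is not Möbius, and suppose $Z\ne\emptyset$. The relatively closed sets
$$Z_N=\{p\in Z:\ |f''(z)-f''(p)|\le N|z-p|\text{ for all }z\in S\cap B(p,1/N)\}$$
cover $Z$. By Baire's theorem there are $N$ and a disc $V$, with $\overline V\subset\Omega$, such that $\emptyset\ne Z\cap V\subset Z_N$.

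On $(S\cap V)\setminus Z$ we have $f'''=\frac32(f'')^2/f'$, which is bounded. So the pointwise Lipschitz constant of $f''$ is bounded on all of $S\cap V$. By (P3), $f''$ is locally Lipschitz there. Proposition 6.1 gives $Z\cap V=\emptyset$, a contradiction.

Thus $f$ is locally Möbius. Since $S$ is connected, $f$ is the restriction of a single Möbius map. ∎

## 7. Proof of Theorem 2

The second derivative can jump at a tangency point. We create such jumps and then open the tangencies slightly.

Fix a $K$-quasiconformal homeomorphism of $\mathbb C$ that is conformal but not Möbius on the unit disc $\mathbb D$. Let $\mu$ be its Beltrami coefficient.

Let $\mathcal P$ be a finite packing in $\mathbb D$. Restrict $\mu$ to the complement of the discs, spread it by the group generated by the reflections in their circles, and extend it by zero. Solving the Beltrami equation gives a $K$-quasiconformal map $F_{\mathcal P}$ fixing $2,3,\infty$. It has coefficient $\mu$ outside the discs. It maps the discs to discs, because it conjugates the reflections to reflections. This is the standard construction of [BKM, §7] and [M1, §4].

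**Lemma 7.1.** *If finite packings $\mathcal P_k$ in $\mathbb D$ converge to a finite packing $\mathcal P$ in $\mathbb D$, then $F_{\mathcal P_k}\to F_{\mathcal P}$ uniformly on $\overline{\mathbb D}\setminus\bigcup\mathcal P$.*

*Proof.* Any subsequential limit $G$ maps the discs of $\mathcal P$ to discs and has coefficient $\mu$ outside $\overline{\mathbb D}$. By Lemma 3.1 it is conformal almost everywhere on $\mathbb D\setminus\bigcup\mathcal P$. So $(G\circ F_{\mathcal P}^{-1},F_{\mathcal P}(\mathcal P))$ is a round pair. Proposition 3.2 and the normalization give $G=F_{\mathcal P}$ outside the discs. ∎

For $t,e\in\mathbb C$, put
$$\begin{aligned}\Theta(F;t,e)={}&\big(F(t+3e)-2F(t+2e)+F(t+e)\big)\\&-\big(F(t-e)-2F(t-2e)+F(t-3e)\big).\end{aligned}$$
This vanishes when $F$ is a quadratic polynomial. Let $V_1,V_2,\dots$ list a countable base of discs compactly contained in $\mathbb D$, each occurring infinitely often.

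We construct finite packings $\emptyset=\mathcal P_0\subset\mathcal P_1\subset\cdots$ without tangencies. At each stage, finitely many points outside the closed discs are *marked*, and finitely many strict inequalities are imposed on the values of the map at these points. Marked points and inequalities are retained at all later stages.

Initially we mark four points whose cross-ratio is changed by $F_{\emptyset}$, and we require that it remain changed. The complement in $\mathbb D$ of the closed discs of $\mathcal P_k$ is connected. By analytic continuation, $F_{\mathcal P_k}$ is then not Möbius on any open part of that complement.

Stage $k$ has three steps. By Lemma 7.1, each step can be made to change the values at marked points as little as we like. We skip the first two steps if $V_k$ is covered by the closed discs of $\mathcal P_{k-1}$.

**Step 1: create a jump.** In $V_k$ choose a closed equilateral triangle of diameter below $1/k$ that avoids the closed discs and the marked points. Subdivide it into $N^2$ equal triangles, with $N$ large. At each vertex add a disc whose radius is half the side of a small triangle. Let $G_N$ be the map of the enlarged packing.

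On each closed interstice between three mutually tangent new discs, $G_N$ is Möbius, as in [H]. Indeed, any two such interstices are Möbius equivalent, and a conformal map between them is determined by the three vertices.

For large $N$ these Möbius maps cannot all be equal. Otherwise Lemma 7.1 would show that $F_{\mathcal P_{k-1}}$ preserves cross-ratios on the triangle. So two interstices meeting at a tangency point $t_k$ carry different Möbius maps $m_1,m_2$.

The map $m_2^{-1}m_1$ preserves both discs tangent at $t_k$, so it is parabolic with fixed point $t_k$. Hence $m_1'(t_k)=m_2'(t_k)$ and $m_1''(t_k)\ne m_2''(t_k)$.

As $e\to0$ along the common tangent direction, the points $t_k\pm je$, $j=1,2,3$, lie in the two open interstices, and
$$\frac{|\Theta(G_N;t_k,e)|}{|e|^2}\to|m_1''(t_k)-m_2''(t_k)|>0.$$
Choose $e_k$ with $0<|e_k|<1/k$ so small that
$$|\Theta(G_N;t_k,e_k)|>k\,\omega(7|e_k|)\,|e_k|^2.\tag{11}$$
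Mark these six points and impose (11) from now on.

**Step 2: open the tangencies.** Shrink the new discs slightly.

**Step 3: fill area.** Add finitely many very small discs that cover at least half of the remaining area. Choose their closures disjoint from each other, from the previous closed discs, and from the marked points. Discs placed in the cells of a fine square grid will do. This defines $\mathcal P_k$.

The union of the $\mathcal P_k$ is a full packing without tangencies. Its residual set $S$ contains every marked point. A subsequence of $F_{\mathcal P_k}$ converges to a quasiconformal homeomorphism $F$ of $\mathbb C$ that maps all the discs to discs. Thus $f=F|_S$ is a quasisymmetric map between measure zero relative Schottky sets in Jordan domains. It satisfies every inequality (11), with $\geq$ in place of $>$.

Suppose $|f''(z)-f''(w)|\le C\omega(|z-w|)$ on $S\cap V$, where $V$ is open and meets $S$. Choose a disc of the base that meets $S$ and has closure in $V$. Since buried points are dense, Step 1 was carried out in this disc for infinitely many $k$.

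For large such $k$, (P3) joins $t_k+e_k$ to the other five marked points by paths in $S\cap V$ of length below $7|e_k|$. Taylor's formula along these paths gives
$$|\Theta(f;t_k,e_k)|\le C'\omega(7|e_k|)\,|e_k|^2,$$
with $C'$ independent of $k$. This contradicts (11). ∎
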